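\documentclass[preprint,10pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\BT}{\widetilde{T}}
\newcommand{\BO}{\widetilde{O}}
\newcommand{\BI}{\widetilde{I}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GEN}[1]{\left\langle #1 \right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
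\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{frontmatter}

\title{Integral group rings of finite groups: projective cancellation and stably free modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all finite groups $G$ for which the finitely generated projective $\Z G$-modules satisfy cancellation. The criterion is stated in terms of the binary polyhedral quotients of $G$. The new cases are those in which $G$ maps onto the binary tetrahedral, octahedral or icosahedral group. It follows that cancellation holds as soon as every stably free $\Z G$-module is free, and that it depends only on the image of $G$ in the totally definite quaternion components of $\Q G$.

We also construct infinitely many groups for which cancellation fails although it holds for every proper quotient. Hence the property cannot be described by finitely many forbidden quotients.
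\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $G$ be a finite group. The integral group ring $\Z G$ has \emph{projective cancellation} if $P\oplus \Z G\cong P'\oplus \Z G$ implies $P\cong P'$ for all finitely generated projective modules $P$ and $P'$. It has \emph{stably free cancellation} if every finitely generated stably free module is free. By a theorem of Jacobinski \cite{Jacobinski}, both properties hold unless $G$ maps onto a binary polyhedral group, that is, a generalized quaternion group $Q_{4n}$ ($n\ge 2$) or one of the binary tetrahedral, octahedral and icosahedral groups $\BT$, $\BO$, $\BI$. Swan found the first failure, for $Q_{32}$ \cite{Swan62}. He later proved that the binary polyhedral groups with projective cancellation are $Q_8$, $Q_{12}$, $Q_{16}$, $Q_{20}$, $\BT$, $\BO$ and $\BI$, and that the list of binary polyhedral quotients does not decide the question, because cancellation fails for $Q_8\times C_2$ \cite{Swan83}. This left the problem of finding all finite groups with projective cancellation. The problem also arises in the homotopy classification of two-dimensional complexes \cite{Johnson}.

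The best results known to us are the following. Nicholson \cite{Nicholson21,Nicholson24} showed that cancellation passes from a quotient $H$ to $G$ if $\Q G$ has no more totally definite quaternion components than $\Q H$ and $K_1(\Z H)$ is represented by units. Combining this with examples of Swan, of Chen \cite{Chen} and of Bley, Hofmann and Johnston \cite{BHJ}, he solved the problem for the groups with no quotient $\BT$, $\BO$ or $\BI$. Some families with such quotients, for example direct products of copies of $\BT$ and $\BI$, are treated in \cite{Swan83,Nicholson24}. In \cite{BHJ} the groups of order at most $383$ with stably free cancellation are found with the help of a computer. Here we settle the problem for all groups with a quotient $\BT$, $\BO$ or $\BI$, and so complete the classification (Theorem~\ref{main}). In particular, the two cancellation properties coincide for integral group rings, which is not true for arbitrary orders \cite{Smertnig}. Moreover, the hypothesis on $K_1(\Z H)$ in Nicholson's theorem can be removed (Corollary~\ref{covers}).

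Our method has a parallel in the work of Jespers, Olteanu, del R\'io and Van Gelder \cite{JOdRVG}. For certain metacyclic groups they generate a subgroup of finite index in the unit group of $\Z G$ one simple component at a time. The part of reduced norm one is covered by elementary matrices which project trivially to all other components. The rest is covered by central units which come from Bass units and project to norms of cyclotomic units. We make the same division for the units of the completions of $\Z G$, where it can be made exact. Elementary matrices and their analogues in crossed products lift a full congruence subgroup from each quaternion component, and this gives a sufficient condition for cancellation (Theorem~\ref{criterion}). When that condition fails, central units might still restore cancellation. For $\BO$ this is ruled out because the reduced norms which occur are exactly those of the powers of one Bass unit (Lemma~\ref{bass}). The idea of separating the quaternion components from the others, and of comparing units with $K_1$, goes back to \cite{Swan83,MOV} and is also basic in \cite{Nicholson21,Nicholson24,BHJ}.

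As an application we exhibit, for every $n\geq 3$, a group of order $3\cdot 2^{3n-1}$ which is minimal among the groups without cancellation and whose only binary polyhedral quotient is $\BT$ (Theorem~\ref{minimal}).

\section{Preliminaries}

In what follows $G$ is a finite group, modules are finitely generated and $g^h=h^{-1}gh$. We write $\Z_p$ for the $p$-adic integers and $\widehat{\Z}=\prod_p\Z_p$. For an abelian group $X$ put $X_p=\Z_p\otimes X$ and $\widehat{X}=\widehat{\Z}\otimes X$. The reduced norm of a semisimple $\Q$-algebra $A$, and its extensions to $A_p$ and $\widehat{A}$, are denoted by $\nr$. If $X$ is a subring of one of these, then $X^\times$ is its unit group and $X^1$ is the group of units of reduced norm one.

Let $\Lambda=\Z G$ and $A=\Q G$. Projective $\Lambda$-modules are locally free \cite{Swan60}, and cancellation holds for those of rank at least two. The map $x\mapsto x\widehat{\Lambda}\cap A$ identifies $A^\times\backslash \widehat{A}^\times/\widehat{\Lambda}^\times$ with the set of isomorphism classes of rank one. The modules attached to $x$ and $y$ are stably isomorphic if and only if $\nr(x^{-1}y)\in \nr(A^\times)\nr(\widehat{\Lambda}^\times)$. For these facts see \cite{Frohlich} or \cite[\S\S 49, 51]{CR}. They amount to the following.

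\begin{proposition}\label{ideles}
The ring $\Lambda$ has projective cancellation if and only if $x\widehat{A}^1\subseteq A^\times x\widehat{\Lambda}^\times$ for every $x\in \widehat{A}^\times$. It has stably free cancellation if and only if this holds for $x=1$.
\end{proposition}

In particular, both properties are inherited by the quotients of $G$. We also need Eichler's strong approximation theorem \cite[\S 51]{CR}: if no simple component of a semisimple $\Q$-algebra $B$ is a totally definite quaternion algebra, then $B^1$ is dense in $\widehat{B}^1$.

The binary polyhedral groups are the non-abelian finite subgroups of the unit group of the real quaternions. The rational group algebra of each of them has exactly one totally definite quaternion component on which the group acts faithfully. Hence the totally definite quaternion components of $\Q G$ are indexed by the set $\N$ of normal subgroups $N$ with $G/N$ binary polyhedral. We denote the projection onto such a component by $\rho_N:\Q G\to A_N$ and put $\Or_N=\rho_N(\Z G)$. Any homomorphism with kernel $N$ from $G$ to the unit quaternions can serve as $\rho_N$. We call $N$ \emph{exceptional} if $G/N$ is $\BT$, $\BO$ or $\BI$.

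Only five of the orders $\Or_N$ will be used. The table gives the centre $R$, the reduced discriminant and a generator of a two-sided ideal $\ida_N$. Here $Q_{4p}$ is generated by a primitive $p$-th root of unity $\zeta_p$ and the quaternion $\qj$.
$$\begin{array}{c|ccccc}
G/N & Q_{12} & Q_{20} & \BT & \BO & \BI \\ \hline
R & \Z & \Z[\frac{1+\sqrt5}{2}] & \Z & \Z[\sqrt2] & \Z[\frac{1+\sqrt5}{2}] \\
\text{discriminant} & 3 & \sqrt5 & 2 & 1 & 1\\
\text{generator of }\ida_N & \zeta_3-\zeta_3^{-1} & \zeta_5-\zeta_5^{-1} & 2(1+\qi) & \sqrt2 & 2
\end{array}$$
These orders are maximal, except the second, which is an Eichler order. All five have class number one and satisfy $\Or_N^1=\rho_N(G)$; see \cite[Chapter V]{Vigneras}, \cite{Swan83} and \cite{KV}. Reduced norms of elements of $A_N^\times$ are totally positive, and every totally positive unit of $R$ is a square. Therefore
\begin{equation}\label{classone}
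\widehat{A}_N^\times=A_N^\times\widehat{\Or}_N^\times,\qquad \widehat{A}_N^1=A_N^1\widehat{\Or}_N^1,\qquad \Or_N^\times=R^\times\rho_N(G).
\end{equation}

If $p$ is prime to the discriminant, then $\Or_{N,p}\cong M_2(R_p)$. In the three other cases $\Or_{N,p}$ has the crossed product form
\begin{equation}\label{crossed}
S\oplus S\pi,\qquad \pi s=\bar{s}\pi\quad (s\in S).
\end{equation}
Here $\pi^2$ is a prime element of $R_p$ and $S=R_p[t]$ is a quadratic algebra in which $t-\bar t$ is a unit. For $Q_{4p}$ take $t=\qj$ and $\pi=\zeta_p-\zeta_p^{-1}$. For $\BT$ and $p=2$ take
\begin{equation}\label{omega}
t=\omega=\tfrac12(-1+\qi+\qj+\qk),\qquad \pi=\tfrac13(2\qi-\qj-\qk).
\end{equation}
We also write $\omega$ for the image of $\omega$ in $\F_4=\Z_2[\omega]/2$. For $x\in\F_4$ we put $\bar x=x^2$ and $\Tr(x)=x+\bar x$.

For $N\in\N$ let $N^+/N$ be the centre of $G/N$, and let $N^*/N$ be its largest normal $2$-subgroup. For $G/N=\BT,\BO,\BI$ we have $G/N^+\cong A_4,S_4,A_5$ and $G/N^*\cong C_3,S_3,A_5$, respectively. For a normal subgroup $M$ of $G$ put
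$$\N(M)=\{N\in\N \mid N \text{ is exceptional and } N^*=M\},\qquad \X(M)=\{N^+\mid N\in\N(M)\}.$$
Suppose that $G/M\cong C_3$, and fix $c\in G\setminus M$ of $3$-power order. Each $K\in\X(M)$ is the kernel of an epimorphism
$$\ell_K:M\to\F_4 \quad\text{with}\quad \ell_K(g^c)=\omega\,\ell_K(g),$$
which is unique up to a scalar. We define
$$\tau_K:M\times M\times M\to\F_4,\qquad \tau_K(g_1,g_2,g_3)=\ell_K(g_1)\,\ell_K(g_2)\,\overline{\ell_K(g_3)}.$$
Whether the $\tau_K$ are linearly independent over $\F_4$ does not depend on these choices.

Throughout the paper the integer $e$ is defined by $|\Hom(G,\{\pm1\})|=2^e$.

\begin{lemma}\label{twists}
Let $N$ be exceptional. The exceptional $L$ with $L^+=N^+$ are the kernels of the maps $\chi\rho_N$ with $\chi\in\Hom(G,\{\pm 1\})$. Their number is $2^e$ if $G/N$ is $\BT$ or $\BI$, and $2^{e-1}$ if $G/N$ is $\BO$.
\end{lemma}
\begin{proof}
The element $-1$ lies in the Frattini subgroup of $\rho_N(G)$, so $\chi\rho_N$ has the same image as $\rho_N$. Conversely, let $L^+=N^+$. The automorphisms of $A_4$, $S_4$ and $A_5$ lift to $\BT$, $\BO$ and $\BI$. So $\rho_L$ can be chosen to agree with $\rho_N$ up to sign, and the sign is a character.

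If $\chi\rho_N$ and $\chi'\rho_N$ have the same kernel $L$, then $\chi\chi'$ is a character of $G/L$. It is trivial on $L^+=N^+$, since $-1$ is a commutator. The only non-trivial character of this kind is the sign character $\nu$ of $\BO$. Twisting by $\nu$ does not change the kernel, because $g\mapsto\nu(g)g$ is an automorphism of $\BO$.
\end{proof}

We close with the known part of the classification. Consider the condition
\begin{itemize}
\item[(Q)] $G$ has at most one normal subgroup with generalized quaternion quotient, and this quotient, if it exists, has order at most $20$.
\end{itemize}

\begin{theorem}[\cite{Nicholson24}, with \cite{Swan83,Chen,BHJ}]\label{known}
Assume that $G$ has no quotient $\BT$, $\BO$ or $\BI$. If $G$ satisfies {\rm (Q)}, then $\Z G$ has projective cancellation. Otherwise $\Z G$ does not have stably free cancellation.
\end{theorem}

In the language of \cite{Nicholson24}, condition (Q) says for these groups that $G$ is an Eichler cover of the trivial group, $Q_8$, $Q_{12}$, $Q_{16}$ or $Q_{20}$. The second assertion rests in part on the computations of \cite{BHJ}. No other computer calculation is used below.

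\section{Lifting units of reduced norm one from the quaternion components of $\Q G$}

The aim of this section is a sufficient condition for projective cancellation. We assume in this section that $G/N$ is one of the five groups in the table for every $N\in\N$.

If $x,y$ are elements of a ring and $1+xy$ is a unit, then so is $1+yx$, and we put
$$v(x,y)=(1+xy)(1+yx)^{-1}.$$
These elements are familiar from Vaserstein's work on $K_1$ \cite{Vaserstein}. They have reduced norm one. In a matrix ring with matrix units $E_{ij}$ they include
\begin{equation}\label{elem}
\begin{gathered}
v(bE_{12},E_{22})=1+bE_{12},\qquad v(bE_{21},E_{11})=1+bE_{21},\\
v((a-1)E_{12},E_{21})=\diag(a,a^{-1}).
\end{gathered}
\end{equation}
For $N\in\N$ consider the congruence subgroups
$$U_{N,p}=\Or_{N,p}^1\cap(1+\ida_{N,p}),\qquad U_N=\prod_p U_{N,p}.$$
Observe that $U_N$ is normal in $\widehat{\Or}_N^\times$.

\begin{lemma}\label{generation}
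Let $N\in\N$.
\begin{enumerate}[label=\rm(\arabic*)]
\item The elements $v(x,y)$ with $x\in\ida_{N,p}$ and $y\in\Or_{N,p}$ generate a dense subgroup of $U_{N,p}$.
\item $\widehat{A}_N^1=A_N^1U_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\Delta=\Or_{N,p}$ and suppose first that $\Delta=M_2(R_p)$. If $\ida_{N,p}=\Delta$, then $U_{N,p}=\SL_2(R_p)$ is generated by elementary matrices. Otherwise $\ida_{N,p}$ is the radical, and every element of $U_{N,p}$ is a product $(1+bE_{21})\diag(a,a^{-1})(1+b'E_{12})$ of elements of $U_{N,p}$. In both cases (\ref{elem}) applies.

Now let $\Delta$ be as in (\ref{crossed}). Then $\ida_{N,p}=\pi^{m_0}\Delta$, with $m_0$ equal to $1$ or $3$. Let $m\geq m_0$ and let $z=1+b\pi^m+b'\pi^{m+1}$ have reduced norm one, where $b,b'\in S$. By successive approximation, it suffices to find $x\in\ida_{N,p}$ and $y\in\Delta$ with $v(x,y)\equiv z \bmod \pi^{m+1}\Delta$. If $xy$ and $yx$ lie in $\pi^m\Delta$, then $v(x,y)\equiv 1+xy-yx \bmod \pi^{m+1}\Delta$.

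For odd $m$ take $x=b(\bar t-t)^{-1}\pi^m$ and $y=t$, so that $xy-yx=b\pi^m$. For even $m$ we have $m-1\ge m_0$, and $\nr(z)=1$ gives $b+\bar b\in\pi^2S$. Hence $d=bt/(t-\bar t)$ satisfies $d-\bar d\equiv b\bmod \pi^2S$. Take $x=d\pi^{m-1}$ and $y=\pi$, so that $xy-yx=(d-\bar d)\pi^m$.

(2) By (\ref{classone}) it is enough to show that $\rho_N(G)$ maps onto $\widehat{\Or}_N^1/U_N$. For $Q_{4p}$, with $p=3$ or $5$, this quotient embeds in the group of elements of norm one of $\F_p[\qj]$. That group has order $4$ and is generated by $\qj$.

In the exceptional cases $\rho_N(G)\cap U_N$ is a normal $2$-subgroup of $\rho_N(G)$. So the images of $\BO$ and $\BI$ have order at least $6$ and $60$, while the quotients embed in $\SL_2(\F_2)$ and $\SL_2(\F_4)$. The group $\BT$ meets $U_N$ trivially, as $-1\notin U_N$. In this case the successive layers of $\widehat{\Or}_N^1/U_N$ embed in $\F_4^\times$, $\F_4$ and $\{b\in\F_4\mid b+\bar b=0\}$, so its order is at most $24=|\BT|$.
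\end{proof}

\begin{lemma}\label{lifting}
Let $N\in\N$ and let $I$ be a two-sided ideal of $\Z_pG$ with $\ida_{N,p}\subseteq\rho_N(I)$. Then every element of $U_{N,p}$ is the image of an element of $(\Z_pG)^1\cap(1+I)$.
\end{lemma}
\begin{proof}
The group $(\Z_pG)^1\cap(1+I)$ is compact, so by Lemma~\ref{generation} we only have to lift the elements $v(x,y)$. Choose preimages $\tilde x\in I$ and $\tilde y\in\Z_pG$, and put $J=I\cap\ker\rho_N$. By the Chinese Remainder Theorem we can change $\tilde x$ by an element of $J$ so that it lies in every maximal two-sided ideal not containing $J$. Any other maximal ideal contains $I$ or $\ker\rho_N$. Thus $1+\tilde x\tilde y$ is invertible modulo every maximal two-sided ideal, and hence is invertible. The element $v(\tilde x,\tilde y)$ is the required lift.
\end{proof}

The next lemma limits the ways in which an exceptional component can be linked to another one.

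\begin{lemma}\label{separation}
Let $N,L\in\N$ be different, with $N$ exceptional. If $p$ is odd or $N^*\neq L^*$, then there is $\beta\in\Z_pG$ with $\rho_N(\beta)=1$ and $\rho_L(\beta)=0$.
\end{lemma}
\begin{proof}
We must show that no simple $\Z_pG$-module is a module over both $\Or_{N,p}$ and $\Or_{L,p}$. Consider one of the five orders and its completion at a prime of the centre above $p$. Except for $Q_{20}$ and $p=5$, this completion is simple modulo its radical. The binary polyhedral group embeds in its unit group, and the units congruent to $1$ modulo the radical form a pro-$p$ group. So the kernel of the binary polyhedral group on the simple module is its largest normal $p$-subgroup.

For $p=2$, a common simple module would therefore have kernel $N^*=L^*$ in $G$. For odd $p$ it would have kernel $N$. This is impossible if $L$ is exceptional, since the kernel would also be $L$. It is impossible for the other $L$ too, since then $G/L$ is metabelian and $G/N$ is not.
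\end{proof}

We say that an exceptional $N$ is \emph{isolated} if there is $\alpha\in\Z_2G$ such that $\rho_N(\alpha)$ generates $\ida_{N,2}$ and $\rho_L(\alpha)=0$ for all $L\in\N\setminus\{N\}$ with $L^*=N^*$.

\begin{theorem}\label{criterion}
Assume that every binary polyhedral quotient of $G$ is one of $Q_{12}$, $Q_{20}$, $\BT$, $\BO$, $\BI$. If at most one member of $\N$ is not exceptional and all exceptional members are isolated, then $\Z G$ has projective cancellation.
\end{theorem}
\begin{proof}
Put $\Lambda=\Z G$ and $A=\Q G=B\times\prod_{N\in\N}A_N$. Let $N$ be exceptional, and let $I$ be the intersection of the kernels of the $\rho_L$ on $\Z_pG$, for $L\in\N\setminus\{N\}$. Multiplying the elements $\beta$ of Lemma~\ref{separation}, and also $\alpha$ if $p=2$, we see that the ideal $\rho_N(I)$ contains $\ida_{N,p}$. By Lemma~\ref{lifting}, every element of $U_N$ lifts to an element of $\widehat{\Lambda}^1$ with image $1$ in $\widehat{A}_L$ for all $L\in\N\setminus\{N\}$. If $N$ is not exceptional, the same lemma with $I=\Z_pG$ shows that every element of $U_N$ has some lift to $\widehat{\Lambda}^1$.

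Let $x\in\widehat{A}^\times$ and $y\in x\widehat{A}^1$. By Proposition~\ref{ideles} we have to show that $y\in A^\times x\widehat{\Lambda}^\times$. Multiplying $x$ and $y$ on the left by the same element of $A^\times$, we may assume by (\ref{classone}) that $x_N\in\widehat{\Or}_N^\times$ for all $N\in\N$. Then $x_N$ normalizes $U_N$, and Lemma~\ref{generation} gives
$$y_N\in\widehat{A}_N^1x_N=A_N^1x_NU_N.$$
So, for a given $N$, we can achieve $y_N=x_N$ by multiplying $y$ on the left by an element of $A_N^1$ and on the right by a lift of an element of $U_N$. This keeps $y$ in $x\widehat{A}^1$. We do it first for the non-exceptional member of $\N$, if there is one, and then for each exceptional member. The later steps do not disturb the earlier ones.

Now $y$ and $x$ differ only in $\widehat{B}$. The group $U=\{u\in\widehat{B}^1\mid (u,1)\in\widehat{\Lambda}^1\}$ is open in $\widehat{B}^1$. Strong approximation yields $\widehat{B}^1=B^1x_BUx_B^{-1}$. Hence $y_B\in B^1x_BU$, as required.
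\end{proof}

\section{Central units and stably free modules for groups with a quotient $\BT$, $\BO$ or $\BI$}

We now derive necessary conditions for stably free cancellation, treating $\BI$, $\BO$ and $\BT$ in this order. The smallest instances, $\BI\times C_2^2$, $\BO\times C_2$ and $\BT\times C_2^2$, are known to fail by \cite{BHJ}. All three arguments start from the following lemma, in which $u_2$ denotes the $2$-adic component of $u$.

\begin{lemma}\label{necessary}
Assume that $\Z G$ has stably free cancellation, and choose $s_N\in\Or_{N,2}^1$ for every exceptional $N$. Then there is $u\in(\widehat{\Z}G)^\times$ with $\nr(u)\in\nr((\Q G)^\times)$ such that, for every exceptional $N$,
$$\rho_N(u_2)=\eta_Ng_Ns_N,$$
where $\eta_N$ is a central unit of $\Or_N$ and $g_N\in\rho_N(G)$.
\end{lemma}
\begin{proof}
Extend $(s_N)$ by $1$ at all other components and primes, obtaining $s\in(\widehat{\Q G})^1$. By Proposition~\ref{ideles} there is $a\in(\Q G)^\times$ with $u=as\in(\widehat{\Z}G)^\times$. Then $\rho_N(a)\in A_N\cap\widehat{\Or}_N^\times=\Or_N^\times$, and we apply (\ref{classone}).
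\end{proof}

\begin{proposition}\label{icosa}
If $G$ maps onto $\BI$ and $\Z G$ has stably free cancellation, then $e\leq1$.
\end{proposition}
\begin{proof}
Suppose not. As $\BI$ is perfect, we may assume that $G=\BI\times C_2^2$. Let $\rho:G\to\BI$ be the projection and put $\Or=\rho(\Z G)$. The four quaternion components are given by the maps $\rho_\chi=\chi\rho$. For $\gamma\in\Z_2G$ we have
$$\rho_\chi(\gamma)\equiv\rho(\gamma)\bmod 2,\qquad \sum_\chi\rho_\chi(\gamma)\equiv0\bmod4.$$
Apply Lemma~\ref{necessary} with $s_1=1+2E_{12}$ and $s_\chi=1$ for $\chi\ne1$. Then $\rho_\chi(u_2)=a_\chi s_\chi$ with $a_\chi\in\Or^\times$, and $b_\chi=a_1^{-1}a_\chi\equiv1\bmod 2$. The only elements of $\BI$ which are scalar modulo $2$ are $\pm1$, so $b_\chi$ is central by (\ref{classone}). The second congruence now reads $2E_{12}+\sum_\chi b_\chi\equiv 0\bmod 4$, which is absurd.
\end{proof}

For $\BO$ we need to know which central units can occur in Lemma~\ref{necessary}. Let $\varepsilon=1+\sqrt2$ and let $c\in\BO$ have order $8$ and reduced trace $\sqrt 2$. The Bass unit $(1+c+c^2)^2-(1+c+\dots+c^7)$ projects to the square of the cyclotomic unit $1+\zeta_8+\zeta_8^2=\zeta_8\varepsilon$. So its reduced norm in the quaternion component is $\varepsilon^4$. The next lemma says that this cannot be improved to $\varepsilon^2$. It is essentially a statement about the Whitehead group of $\BO$ (compare \cite{MOV,Swan83}), and we give a direct proof.

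\begin{lemma}\label{bass}
Let $\rho$ be the projection of $\Q\BO$ onto its totally definite quaternion component. If $u\in(\widehat{\Z}\BO)^\times$ and $\nr(u)=\nr(a)$ for some $a\in(\Q\BO)^\times$, then $\nr(\rho(u))\in\GEN{\varepsilon^4}$.
\end{lemma}
\begin{proof}
Put $C=\GEN{c}$ and $z=c^4$. Let $\delta$ be the determinant of left multiplication by $u$ on the free right $\widehat{\Z}C$-module $\widehat{\Z}\BO$. The value of $\delta$ at a character $\lambda$ of $C$ is the determinant of $u$ in the representation induced from $\lambda$. Hence $\delta$ depends only on $\nr(u)$, and $\delta\in\Q C\cap(\widehat{\Z}C)^\times=(\Z C)^\times$.

Let $\lambda(c)=\zeta_8$. The induced representation is the sum of the two-dimensional representation afforded by $\rho$ and its symmetric cube. The latter is irreducible and symplectic, with rational character. So the determinant of $a$ in it is a positive unit of $\Z$. Thus $\lambda(\delta)=\nr(\rho(u))$. This is a totally positive unit, say $\varepsilon^{2m}$.

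Let $Q=\GEN{c,b}\cong Q_{16}$ be a Sylow $2$-subgroup, with $b^2=z$ and $c^b=c^{-1}$. Left multiplication by $u_2$ is given by a matrix in $\GL_3(\Z_2Q)$. Since $\Z_2Q$ is local, this matrix can be reduced by elementary operations to $\diag(\alpha+\beta b,1,1)$, with $\alpha,\beta\in\Z_2C$. Therefore
$$\delta=\alpha\bar\alpha-\beta\bar\beta z,$$
where the bar inverts $c$. Exactly one of $\alpha$ and $\beta$ has odd augmentation. Multiplying $\alpha+\beta b$ on the right by $b$ replaces $\delta$ by $-z\delta$ and does not change $\lambda(\delta)$. So we may assume that $\alpha$ has odd augmentation.

Write $\delta=\sum d_ic^i$, so that $d_i=d_{-i}$. The augmentation of $\delta$ is congruent to $1$ modulo $4$, hence equal to $1$. Also $d_0$ is odd, because the coefficient of $z$ in $\beta\bar\beta$ is even. The image of $\delta$ in $\Z(C/\GEN{z})$ has coefficients $d_0+d_4$, $d_1+d_3$, $2d_2$, $d_1+d_3$. It is a group element, since $\Z C_4$ has only trivial units \cite{Higman}. Hence $d_4=1-d_0$, $d_3=-d_1$ and $d_2=0$, and
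$$\varepsilon^{2m}=\lambda(\delta)=2d_0-1+2d_1\sqrt2\equiv1\bmod 2\sqrt2.$$
As $\varepsilon^2\equiv-1\not\equiv 1\bmod2\sqrt2$, the integer $m$ is even.
\end{proof}

\begin{proposition}\label{octa}
Assume that $\Z G$ has stably free cancellation, that $G/M\cong S_3$ and that $\N(M)$ is not empty. Then $e=1$ and the natural map $M\to\prod_{K\in\X(M)}M/K$ is surjective.
\end{proposition}
\begin{proof}
Let $\N(M)=\{N_1,\dots,N_n\}$. We prove that $M\to\prod_i M/N_i^+$ is surjective. This forces the $N_i^+$ to be different, so that $e=1$ by Lemma~\ref{twists}.

Let $\Or$ be the order spanned by $\BO$ and identify $\Or_2$ with $M_2(\Z_2[\sqrt2])$. Then $\Or_2/2\Or_2=M_2(\F_2[t])$, where $t$ is the class of $\sqrt2$ and $t^2=0$. Put $\Sigma=\SL_2(\F_2)\cong S_3$. Under conjugation by $\Sigma$, the matrices of trace zero in $M_2(\F_2)$ decompose as $\F_2\cdot1\oplus V$. Here $V$ consists of $0$ and the three involutions of $\Sigma$, and is an absolutely simple module. Thus
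$$\SL_2(\F_2[t])=\GEN{1+t}\times (1+tV)\Sigma.$$
The group $\BO$ maps onto $\Sigma$ with kernel $Q_8$. Since $\qi\not\equiv1\bmod2$, the image of $Q_8$ is isomorphic to $Q_8/\{\pm1\}$ as a $\Sigma$-module, and so equals $1+tV$. The projection of $\BO$ to $\GEN{1+t}$ is trivial or is the sign character. Conjugation by $1+tw$, where $w\in\Sigma$ has order $3$, interchanges these possibilities, because $w+w^2=1$. So we can choose the identification in such a way that $\BO$ has image $(1+tV)\Sigma$.

All automorphisms of $\Sigma$ are inner. Hence we can choose epimorphisms $\rho_i:G\to\BO$ with kernel $N_i$ which induce the same map $\sigma:G\to\Sigma$. Then
$$\rho_i(g)\equiv(1+tc_i(g))\sigma(g)\bmod2,$$
where $c_i:G\to V$ is a $1$-cocycle whose restriction to $M$ is an epimorphism with kernel $N_i^+$.

Suppose that $(c_i):M\to V^n$ is not surjective. Its image is a proper submodule, so there is a non-empty set $J$ of indices such that $\sum_{i\in J}c_i$ vanishes on $M$. This sum is then a cocycle of $\Sigma$. We have $H^1(\Sigma,V)=0$, since the normal subgroup of order $3$ has no non-zero fixed point. After conjugating one $\rho_i$ with $i\in J$ by an element of $Q_8$, we may therefore assume that $\sum_{i\in J}c_i=0$. For $\gamma\in\Z_2G$ write $\rho_i(\gamma)\equiv\sigma(\gamma)+t\,d_i(\gamma)\bmod 2$, with $\sigma(\gamma),d_i(\gamma)\in M_2(\F_2)$. By linearity,
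\begin{equation}\label{relation}
\sum_{i\in J}d_i(\gamma)=0\qquad\text{for all }\gamma\in\Z_2G.
\end{equation}

Fix $j\in J$. Apply Lemma~\ref{necessary} with $s_j=\diag(\varepsilon,\varepsilon^{-1})$, which reduces to $1+t$, and with $s_i=1$ for $i\neq j$. We get $\rho_i(u_2)=\eta_ig_is_i$. Lemma~\ref{bass}, applied to the image of $u$ in $\widehat{\Z}(G/N_i)$, gives $\eta_i^2\in\GEN{\varepsilon^4}$. Hence $\eta_i\in\pm\GEN{\varepsilon^2}$ and $\eta_i\equiv1\bmod2$. It follows that $d_i(u_2)\sigma(u_2)^{-1}$ lies in $V$ for $i\neq j$, and in $1+V$ for $i=j$. This contradicts (\ref{relation}), as $1\notin V$.
\end{proof}

For the rest of the section let $G/M\cong C_3$ and $\X(M)=\{K_1,\dots,K_m\}$, with $m\geq1$. We use the elements (\ref{omega}). Put $W=\Z_2[\omega]$ and $\Delta=W\oplus W\pi$, and call $b$ the \emph{odd part} of $a+b\pi$. For $x\in\F_4$ let $[x]\in\{0,1,\omega,\omega^2\}\subseteq W$ be its multiplicative lift. Set
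$$q(0)=1,\qquad q(1)=\qi,\qquad q(\omega)=\qj,\qquad q(\omega^2)=\qk.$$
For $x\neq0$ we have $q(x)=\frac13(1+2\omega)+[x]\pi$, so $q(x)$ has odd part $[x]$ for every $x$. A direct check gives
\begin{gather}
q(x)^\omega=q(\omega x),\qquad q(x)q(y)=(-1)^{\Tr(\omega x\bar y)}q(x+y),\qquad q(x)q(\omega^2x)q(\omega x)=1,\label{qrules}\\
[x+y]\equiv[x]+[y]+2[\bar x\bar y]\bmod 4.\label{witt}
\end{gather}

The automorphism group of $\BT$ is transitive on the elements of order $3$. So we can choose epimorphisms $\rho_i:G\to\BT$ with $\rho_i^{-1}(\{\pm1\})=K_i$ and $\rho_i(c)=\omega$, where $c$ is the element used to define the $\ell_K$. We may then take $\ell_{K_i}$ to be given by $\rho_i(g)=\pm q(\ell_{K_i}(g))$. By Lemma~\ref{twists}, the $n=2^em$ maps $\chi\rho_i$ represent the members of $\N(M)$. Together they define a homomorphism $\rho:\Z_2G\to\Delta^n$, whose image we call $\Gamma$. Operations on $n$-tuples are performed coordinatewise.

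For $g\in M$ write $\rho(g)=(-1)^dq(x)$, with $d\in\F_2^n$ and $x\in\F_4^n$. The vectors $x$ which occur form an $\F_4$-subspace $C$. Their coordinates are the $\ell_{K_i}(g)$, each repeated $2^e$ times. Let $D=\{d\in\F_2^n\mid(-1)^d\in\rho(M)\}$. By (\ref{qrules}) we have $\rho(gg^{c^2}g^c)=(-1)^d$, and therefore
\begin{equation}\label{image}
\rho(M)=\{(-1)^dq(x)\mid d\in D,\ x\in C\}.
\end{equation}
By (\ref{qrules}) again, $D$ contains the $\F_2$-span $D_0$ of the vectors $\Tr(x\bar y)$ with $x,y\in C$. The elements $(-1)^dq(x)\omega^a$ with $d\in D_0$ and $x\in C$ form a normal subgroup of $\rho(G)$ with quotient $D/D_0$. Hence $\dim D/D_0\leq e$.

Write $DC$ for the $\F_4$-span of the products $dx$ with $d\in D$ and $x\in C$, and define $D_0C$ in the same way. Over $\F_4$ the space $D_0$ has the same span as the vectors $x\bar y$. So $D_0C$ is spanned by the vectors $xy\bar z$ with $x,y,z\in C$. In particular it contains $x=xx\bar x$ and $\bar x\bar y=xx\bar y$.

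\begin{lemma}\label{codes}
We have $DC=\F_4^n$ if and only if either $e=0$ and the functions $\tau_{K_i}$ are linearly independent, or $e=1$ and $M\to\prod_iM/K_i$ is surjective.
\end{lemma}
\begin{proof}
If $e=0$, then $DC=D_0C$ is spanned by the values of $(\tau_{K_1},\dots,\tau_{K_m})$, and the claim follows. Let $e\ge1$ and put $r=\dim C\le m$. Note that $r=m$ if and only if $M\to\prod_iM/K_i$ is surjective. We have $\dim D_0C\leq m$, and so $\dim DC\leq m+er$. This can reach $2^em$ only if $e=1$ and $r=m$.

Conversely, let $e=1$ and $r=m$, and let $\chi$ be the non-trivial character. The coordinates come in pairs $(\rho_i,\chi\rho_i)$, and $C$ contains the characteristic vector $f_i$ of each pair. Choose $g\in M$ with $\chi(g)=-1$. The corresponding $d\in D$ has exactly one non-zero coordinate in each pair. So the vectors $f_i$ and $df_i$ of $DC$ span $\F_4^n$.
\end{proof}

\begin{proposition}\label{tetra}
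If $DC=\F_4^n$, then $\Gamma$ contains $2W^n\pi$. If $\Z G$ has stably free cancellation, then $DC=\F_4^n$.
\end{proposition}
\begin{proof}
The ring $\Gamma$ is the left $W$-span of $\rho(M)$. By (\ref{image}), the odd parts of its elements form the $W$-module $\Gamma_1$ spanned by the vectors $(-1)^d[x]$ with $d\in D$ and $x\in C$. If $\gamma$ has odd part $b$, then $\omega\gamma-\gamma\omega=(\omega-\bar\omega)b\pi$. As $\omega-\bar\omega$ is a unit, $\Gamma_1\pi\subseteq\Gamma$. Moreover $\Gamma_1$ contains $[x]-(-1)^d[x]=2[dx]$. If $DC=\F_4^n$, then the vectors $[dx]$ span $W^n$ by Nakayama's Lemma. This proves the first assertion.

Let $x_1,\dots,x_r$ be a basis of $C$ and let $E$ be the preimage of $DC$ in $W^n$. By (\ref{witt}), and since $\bar x\bar y\in DC$ for $x,y\in C$, all generators of $\Gamma_1$ lie in $\sum_jW[x_j]+2E$. The $[x_j]$ are independent modulo $2$ and belong to $E$. Consequently
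\begin{equation}\label{odd}
\Gamma_1 \text{ has image } C \text{ in } \F_4^n,\qquad \Gamma_1\cap2W^n\subseteq2E.
\end{equation}

Assume stably free cancellation and let $y\in\F_4^n$. The coordinates of $1+2[y]\pi$ have reduced norm in $1+8\Z_2$. So there is $\mu\in(1+4\Z_2)^n$ such that $s=\mu(1+2[y]\pi)$ has reduced norm one. The central units are now $\pm 1$, and Lemma~\ref{necessary} provides $h\in\BT^n$ with $hs\in\Gamma$. The coordinates of an element of $\Gamma$ agree modulo $\pi$. After multiplying on the left by a power of $\omega$, we may therefore assume that $h\in Q_8^n$, say $h=(-1)^dq(x)$ with $d\in\F_2^n$ and $x\in\F_4^n$.

The odd part of $hs$ reduces to $x$ modulo $2$. So $x\in C$ by (\ref{odd}), and $q(x)\in\rho(M)$ by (\ref{image}). Hence $(-1)^ds\in\Gamma$. The odd part of this element is congruent to $2[y]$ modulo $4$, and (\ref{odd}) shows that $y\in DC$.
\end{proof}

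\section{Application: The finite groups $G$ such that $\Z G$ has projective cancellation}

We first combine the previous two sections into the classification, and then look at its consequences. Recall that, for $G/M\cong C_3$ or $S_3$, the members of $\X(M)$ are the kernels of those epimorphisms onto $A_4$ or $S_4$ which induce the quotient $G/M$ and lift to $\BT$ or $\BO$.

\begin{theorem}\label{main}
The following are equivalent for a finite group $G$.
\begin{enumerate}[label=\rm(\arabic*)]
\item $\Z G$ has projective cancellation.
\item $\Z G$ has stably free cancellation.
\item $G$ satisfies {\rm (Q)} and one of the following conditions.
\begin{enumerate}[label=\rm(\alph*)]
\item $G$ has no quotient $\BT$, $\BO$ or $\BI$.
\item $G$ has exactly one subgroup of index $2$, and the map $M\to\prod_{K\in\X(M)}M/K$ is surjective for every normal subgroup $M$ with $G/M\cong C_3$ or $S_3$.
\item $G$ has no subgroup of index $2$, and the functions $\tau_K$, $K\in\X(M)$, are linearly independent over $\F_4$ for every normal subgroup $M$ of index $3$.
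\end{enumerate}
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). Assume (2). If (Q) fails, then it fails for a quotient $G/(N\cap L)$, where $G/N$ and $G/L$ are generalized quaternion groups and possibly $N=L$. This quotient is metabelian, so it has no quotient $\BT$, $\BO$ or $\BI$. This contradicts Theorem~\ref{known}, and hence (Q) holds. If (a) does not hold, then Propositions~\ref{icosa}, \ref{octa} and \ref{tetra}, together with Lemma~\ref{codes}, show that $e\leq1$ and that (b) or (c) holds.

Assume (3). Case (a) is Theorem~\ref{known}. In cases (b) and (c) the group $G$ has no quotient $C_2^2$, and so no quotient $Q_8$ or $Q_{16}$. By (Q), at most one member of $\N$ is not exceptional, and the corresponding quotient is $Q_{12}$ or $Q_{20}$. In view of Theorem~\ref{criterion}, it remains to show that every exceptional $N$ is isolated. Put $M=N^*$. For $G/L\cong Q_{12}$ or $Q_{20}$ the group $G/L^*$ is dihedral of order $6$ or $10$. So the non-exceptional member matters only when $G/M\cong S_3$.

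Let $G/N\cong\BT$. By Lemma~\ref{codes} and Proposition~\ref{tetra} there is $\alpha\in\Z_2G$ with $\rho_N(\alpha)=2\pi$ and $\rho_L(\alpha)=0$ for the other $L\in\N(M)$. The element $2\pi$ generates $\ida_{N,2}$.

Let $G/N\cong\BI$. By Lemma~\ref{twists} the set $\N(M)$ has at most two elements. If it has one, take $\alpha=2$. If $\N(M)=\{N,L\}$, choose $g\in L\setminus N$. Then $\rho_N(g)=-1$, and we take $\alpha=1-g$.

Let $G/N\cong\BO$. Then (b) holds, and $L\mapsto L^+$ is a bijection $\N(M)\to\X(M)$ by Lemma~\ref{twists}. Let $M_0$ be the non-exceptional member of $\N$ if it exists and satisfies $M_0^*=M$, and put $M_0=M$ otherwise. The image of $M_0$ in $\prod_{L\in\N(M)}M/L^+$ is a $G$-submodule of index at most $2$. All composition factors of this product have order $4$, so the image is the whole product. Since the product is the Frattini quotient of $\prod_{L\in\N(M)}M/L$, the group $M_0$ also maps onto the latter. Hence there is $g\in M_0$ with $\rho_N(g)=\qi$ and $\rho_L(g)=1$ for the other $L\in\N(M)$. Take $\alpha=1-g$. Its image $1-\qi$ generates $\ida_N$, because $(1-\qi)/\sqrt2\in\BO$.
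\end{proof}

\begin{corollary}\label{covers}
Let $L$ be a normal subgroup of $G$ such that $\Q G$ and $\Q(G/L)$ have the same number of totally definite quaternion components. Then $\Z G$ has projective cancellation if and only if $\Z(G/L)$ has.
\end{corollary}
\begin{proof}
The hypothesis says that $L$ lies in every member of $\N$. If $N$ is exceptional, then every $\chi\in\Hom(G,\{\pm1\})$ is trivial on $\ker\rho_N\cap\ker\chi\rho_N$, which contains $L$ by Lemma~\ref{twists}. So condition (3) of Theorem~\ref{main} is the same for $G$ and for $G/L$.
\end{proof}

\begin{example}
Let $G=\BT^a\times\BI^b\times F$, with $a,b\ge0$ and $F$ one of $1$, $C_2$, $Q_{12}$, $Q_{20}$, $\BO$. Then $e\leq1$. In a generalized quaternion quotient, the image of $\BT^a\times\BI^b$ lies in a cyclic subgroup of index $2$. It is therefore central of odd order, hence trivial, and (Q) holds. The factors of order $4$ in a chief series of $G$ have pairwise different centralizers, so $|\X(M)|\leq1$ whenever $G/M\cong C_3$ or $S_3$. Thus $\Z G$ has projective cancellation.
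\end{example}

Condition (b) has minimal violations of every size. For $n\geq3$ let
$$P_n=\{(q_1,\dots,q_n)\in Q_8^n\mid q_1\cdots q_n=\pm1\},\qquad G_n=(P_n\rtimes\GEN{\omega})\times C_2,$$
where $\omega$ acts by conjugation on each coordinate. The order of $G_n$ is $3\cdot2^{3n-1}$.

\begin{theorem}\label{minimal}
Let $n\geq3$. Every binary polyhedral quotient of $G_n$ is isomorphic to $\BT$. There is a stably free $\Z G_n$-module which is not free, but $\Z H$ has projective cancellation for every proper quotient $H$ of $G_n$.
\end{theorem}
\begin{proof}
We identify $P_n/\{\pm1\}^n$ with $C=\{x\in\F_4^n\mid\sum x_i=0\}$, and write $f_1,\dots,f_n$ for the standard basis of $\F_4^n$. An element of $P_n$ with class $x$ has square $(-1)^{x\bar x}$. The vectors $x\bar x$ include all vectors of weight $2$ or $3$ in $\F_2^n$, so they span $\F_2^n$. Hence $\{\pm1\}^n$ is the Frattini subgroup of $P_n$. As $\omega$ has no non-zero fixed point on $C$, the group $G_n$ has exactly one non-trivial character $\chi$ with values $\pm1$. Its Sylow $2$-subgroup $M=P_n\times C_2$ is normal. The only binary polyhedral group with a normal Sylow $2$-subgroup and at most one subgroup of index $2$ is $\BT$. This proves the first claim.

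The coordinate projections $\rho_i:G_n\to\BT$ give different members $K_1,\dots,K_n$ of $\X(M)$. We show that there are no others. An epimorphism $G_n\to\BT$, normalized as in the previous section, induces a non-zero linear form $\ell$ on $C$. It also restricts to a character of $\{\pm1\}^n$, which is the product of the coordinates in some set $J$. Comparing squares gives
$$\ell(x)\overline{\ell(x)}=\sum_{i\in J}x_i\bar x_i\qquad(x\in C).$$
Clearly $J$ is not empty. If $J$ contained every index, then $\ell$ would vanish on all $f_i+f_j$, and these span $C$. So there is $h\notin J$. If $i,j\in J$ were different, then $\ell$ would vanish on $f_i+f_j$ and on $f_i+\omega f_j+\omega^2f_h$, but not on their sum. Hence $J=\{i\}$ and $\ell$ is a multiple of $x_i$.

The image of $M$ in $\prod_iM/K_i$ has order $4^{n-1}$. By Theorem~\ref{main}, $\Z G_n$ does not have stably free cancellation.

Now let $H=G_n/L$ with $L\neq1$, and assume that $H$ maps onto $\BT$, as otherwise (a) applies. The kernels of the $2n$ maps $\rho_i$ and $\chi\rho_i$ intersect trivially. If $\chi$ is trivial on $L$, there is therefore an $i$ such that neither $\rho_i$ nor $\chi\rho_i$ factors through $H$. Any $n-1$ coordinates are independent on $C$, so $H$ satisfies (b). If $\chi$ is not trivial on $L$, then $H$ has no subgroup of index $2$. The vectors $x\bar x$ span $\F_4^n$ and no coordinate vanishes on $C$, so the vectors $xy\bar x$ with $x,y\in C$ span $\F_4^n$. Hence the $\tau_{K_i}$ are linearly independent and $H$ satisfies (c).
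\end{proof}

\begin{remark}
Condition (c) is not automatic either. Choose $21$ pairwise non-proportional non-zero linear forms on $\F_4^3$, and let $C\subseteq\F_4^{21}$ be the image of the map they define. Let $M\leq Q_8^{21}$ be generated by the $q(x)$ with $x\in C$, and put $G=M\rtimes\GEN{\omega}$. By (\ref{qrules}), each $q(x)$ has trivial cube in $G/G'$, so $G$ has no subgroup of index $2$. The coordinates give $21$ members of $\X(M)$. However, the vectors $xy\bar z$ with $x,y,z\in C$ span a space of dimension at most $6\cdot3=18$. Hence $\Z G$ has a stably free module which is not free, although $G/G'$ has order $3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BHJ} W. Bley, T. Hofmann, H. Johnston, Determination of the stably free cancellation property for orders, arXiv:2407.02294.

\bibitem{Chen} H.-F. Chen, Ph.D. thesis, University of Chicago, 1986.

\bibitem{CR} C.W. Curtis, I. Reiner, Methods of Representation Theory, Vol. II, Wiley, New York, 1987.

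\bibitem{Frohlich} A. Fr\"ohlich, Locally free modules over arithmetic orders, J. Reine Angew. Math. 274/275 (1975) 112--124.

\bibitem{Higman} G. Higman, The units of group-rings, Proc. London Math. Soc. (2) 46 (1940) 231--248.

\bibitem{Jacobinski} H. Jacobinski, Genera and decompositions of lattices over orders, Acta Math. 121 (1968) 1--29.

\bibitem{JOdRVG} E. Jespers, G. Olteanu, \'A. del R\'io, I. Van Gelder, Group rings of finite strongly monomial groups: central units and primitive idempotents, J. Algebra 387 (2013) 99--116.

\bibitem{Johnson} F.E.A. Johnson, Stable Modules and the D(2)-Problem, London Math. Soc. Lecture Note Ser. 301, Cambridge University Press, 2003.

\bibitem{KV} M. Kirschmer, J. Voight, Algorithmic enumeration of ideal classes for quaternion orders, SIAM J. Comput. 39 (2010) 1714--1747.

\bibitem{MOV} B. Magurn, R. Oliver, L. Vaserstein, Units in Whitehead groups of finite groups, J. Algebra 84 (1983) 324--360.

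\bibitem{Nicholson21} J. Nicholson, A cancellation theorem for modules over integral group rings, Math. Proc. Cambridge Philos. Soc. 171 (2021) 317--327.

\bibitem{Nicholson24} J. Nicholson, The cancellation property for projective modules over integral group rings, arXiv:2406.08692.

\bibitem{Smertnig} D. Smertnig, A note on cancellation in totally definite quaternion algebras, J. Reine Angew. Math. 707 (2015) 209--216.

\bibitem{Swan60} R.G. Swan, Induced representations and projective modules, Ann. of Math. (2) 71 (1960) 552--578.

\bibitem{Swan62} R.G. Swan, Projective modules over group rings and maximal orders, Ann. of Math. (2) 76 (1962) 55--61.

\bibitem{Swan83} R.G. Swan, Projective modules over binary polyhedral groups, J. Reine Angew. Math. 342 (1983) 66--172.

\bibitem{Vaserstein} L.N. Vaserstein, On the stabilization of the general linear group over a ring, Math. USSR-Sb. 8 (1969) 383--400.

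\bibitem{Vigneras} M.-F. Vign\'eras, Arithm\'etique des alg\`ebres de quaternions, Lecture Notes in Math. 800, Springer, Berlin, 1980.

\end{thebibliography}

\end{document}
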